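\documentclass[11pt]{article}
\usepackage{a4wide}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage{hyperref}

\newtheorem{definition}{Definition}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}

\newcommand{\Oh}{\mathcal{O}}
\newcommand{\Tt}{\mathcal{T}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\poly}{poly}
\DeclareMathOperator{\vol}{vol}

\begin{document}

\title{Determining $k$-edge-connected components in truly linear time}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We give a Las Vegas algorithm that finds the $k$-edge-connected components of an undirected multigraph in expected time $\Oh(m+n)+2^{k^{\Oh(1)}}$, where the hidden constants do not depend on $k$. Hence the expected time is linear for all $k\le(\log n)^c$, for an absolute constant $c>0$. We first show how to shrink a graph while preserving the small cuts between a few terminals. We then apply this to a random sample of the vertices and recover an entire $k$-partial Gomory--Hu tree.
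\end{abstract}

\section{Introduction}

Let $G$ be an undirected multigraph with $n$ vertices and $m$ edges. We write $\lambda(u,v)$ for the least number of edges whose removal separates $u$ from $v$. The condition $\lambda(u,v)\ge k$ defines an equivalence relation, whose classes are the \emph{$k$-edge-connected components} of $G$. The known bounds for computing them depend on $k$ as follows.

\paragraph{$\mathbf{k\le 3}$.}
Linear time algorithms are classical. See Tarjan~\cite{Tarjan} for $k=2$, and Hopcroft and Tarjan~\cite{HT} together with Galil and Italiano~\cite{GI} for $k=3$.

\paragraph{$\mathbf{k=4}$ and $\mathbf{k=5}$.}
Nadara, Radecki, Smulewicz and Soko{\l}owski~\cite{NRSS}, and independently Georgiadis, Italiano and Kosinas~\cite{GIK}, solved the case $k=4$ in deterministic linear time. Kosinas~\cite{Kosinas} did the same for $k=5$. These algorithms classify cuts by their position in a DFS tree.

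\paragraph{Fixed $\mathbf{k}$.}
Hariharan, Kavitha and Panigrahi~\cite{HKP} obtained time $\Oh(m+k^3n\log^{\Oh(1)}n)$. Korhonen~\cite{Korhonen} removed the logarithms with a deterministic algorithm running in time $\Oh(m)+k^{\Oh(k^2)}n$. This is linear for each constant $k$, but on sparse graphs the bound is superlinear as soon as $k$ grows.

\paragraph{Arbitrary $\mathbf{k}$.}
The components can be read off a Gomory--Hu tree~\cite{GH}, which can be built in time $m^{1+o(1)}$~\cite{ALPS,AKL}. In unweighted graphs, polylogarithmically many maximum flows suffice~\cite{Simple}, and a recent preprint announces maximum flow in near-linear time~\cite{Flow}. Linear time has also been announced for the global minimum cut~\cite{MinCut}. However, a minimum cut only tells us whether there is more than one component.

\subsection{Our results}

We show that $k$ need not multiply the size of the graph at all.

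\begin{theorem}\label{thm:main}
There is a Las Vegas word RAM algorithm that, given an undirected multigraph and an integer $k\ge2$, computes its $k$-edge-connected components and a $k$-partial Gomory--Hu tree in expected time
\[\Oh(m+n)+2^{k^{\Oh(1)}}.\]
The hidden constants are absolute. In particular, for some constant $c>0$, the expected time is $\Oh(m+n)$ whenever $k\le(\log n)^c$.
\end{theorem}

The tree encodes a minimum cut for every pair with $\lambda(u,v)<k$, so it describes the $j$-edge-connected components for all $j\le k$. To our knowledge, no linear bound for general graphs was known for any unbounded function $k=k(n)$. Running times of the form $\Oh(m+n)+f(k)$ are called \emph{truly linear} by Bumpus et al.~\cite{TLFPT}. Korhonen, Lokshtanov and Saurabh~\cite{KLS} obtained such bounds for graphs of bounded treewidth; our graphs are unrestricted.

Within the same time, we also construct a graph with $k^{\Oh(1)}|T|$ edges that preserves the minimum cuts of size below $k$ between subsets of a given set $T$ (Theorem~\ref{thm:sparsify}). Chalermsook et al.~\cite{Mimick} introduced such graphs and built them, with $\Oh(k^4|T|)$ edges, in time $m(k\log n)^{\Oh(k)}$.

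Theorem~\ref{thm:main} has two limitations. Unlike the algorithms of~\cite{NRSS,Korhonen}, ours is randomized, although its output is always correct. Also, we do not reach $\Oh(m+n)$ for all $k$. Such a bound would give a linear time test for bipartite perfect matching (Section~\ref{sec:open}).

\subsection{Organization of the work}

Section~\ref{sec:decomposition} splits the graph into parts that no small cut divides evenly. Unbreakability of this kind goes back to~\cite{KT,Bisection} and is central in~\cite{Korhonen}. Section~\ref{sec:search} finds local minimum cuts in these parts in constant time per unit of flow. It is guided by short hash values, which are occasionally misleading, and it checks all its flows together afterwards. Section~\ref{sec:sparsify} builds the small graph for a set of terminals, following the decompose-and-shrink scheme of~\cite{Mimick}. Section~\ref{sec:tree} proves Theorem~\ref{thm:main} by sampling, recursing, filtering and recursing again, a pattern borrowed from Karger, Klein and Tarjan~\cite{KKT}. Section~\ref{sec:open} lists open problems. Throughout, small subproblems are solved by table lookup, as in~\cite{GT,KLS}.

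\section{Preliminaries}

\paragraph{Graphs.}
Parallel edges are allowed and loops are discarded. For vertex sets $S,S'$, let $\delta(S)$ be the number of edges leaving $S$, let $e(S,S')$ be the number of edges between $S$ and $S'$, and let $\vol(S)$ be the sum of degrees in $S$.

\emph{Degree reduction} replaces each vertex of degree $d>3k$ by a path on $\lceil d/k\rceil$ vertices. Consecutive vertices are joined by $k$ parallel edges, and each receives at most $k$ original edges. One vertex of the path stands for the original vertex. The maximum degree becomes at most $3k$, the number of edges at most triples, and the cuts with fewer than $k$ edges are unchanged.

\paragraph{Tables.}
We use a word RAM with words of $\Theta(\log(n+m))$ bits and uniform random integers. A quantity is \emph{polynomial}, or $\poly(k)$, if it is at most $k^C$ for an absolute constant $C$.

We use a constant number of functions on strings of $\poly(k)$ bits, each computable by exhaustive search. They are tabulated once, in time $2^{\poly(k)}$, and shared by all recursive calls. For a small enough $c$ and $k\le(\log n)^c$, this takes time $\Oh(n)$ and every such string fits in a word. We assume this bound on $k$ until the end of Section~\ref{sec:tree}. A subproblem on a graph of polynomial size can then be solved \emph{by lookup}, in the time needed to encode it and decode the answer.

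\paragraph{Minimal cuts.}
Give each vertex $v$ an integer $\sigma(v)\ge0$, and put $g(W)=\delta(W)+\sum_{v\in W}\sigma(v)$. Then $g(X)+g(Y)$ is at least $g(X\cap Y)+g(X\cup Y)$ (submodularity) and at least $g(X\setminus Y)+g(Y\setminus X)$ (posimodularity). For a nonempty set $A$, let $\mu(A)=\min_{W\supseteq A}g(W)$. By submodularity, one minimizer is contained in all others; we call it $W_A$. For singletons we write $\mu(u)$ and $W_u$. The following facts are standard.

\begin{lemma}\label{lem:minimal}
\begin{enumerate}[(a)]
\item If $B\subseteq W_A$, then $W_B\subseteq W_A$.
\item If $W_A$ meets $W_B$, then $A$ meets $W_B$ or $B$ meets $W_A$.
\item The sets $W_u$ are connected, and any two are nested or disjoint.
\end{enumerate}
\end{lemma}
\begin{proof}
In (a), $g(W_A\cup W_B)\ge g(W_A)$ gives $g(W_A\cap W_B)\le g(W_B)$. If (b) failed, posimodularity would make $W_A\setminus W_B$ a smaller minimizer for $A$. For (c), the component of $W_u$ containing $u$ is a minimizer, and the rest follows from (a) and (b).
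\end{proof}

By making $\sigma$ large on a set of forbidden vertices and zero elsewhere, we may apply the lemma to minimum cuts avoiding that set.

\paragraph{Cut trees.}
Let $T$ be a nonempty set of vertices, called \emph{terminals}.

\begin{definition}
A \emph{cut tree} for $(G,T)$ is a tree whose nodes, called \emph{bags}, partition $V(G)$ and each contain a terminal. Every tree edge $\beta\beta'$ must induce a cut with fewer than $k$ edges which is a minimum cut between a terminal in $\beta$ and a terminal in $\beta'$. The tree is \emph{complete} if $\lambda(u,v)\ge k$ for all terminals $u,v$ sharing a bag.
\end{definition}

In a complete cut tree, the smallest cut on the path between two terminals in different bags is a minimum cut between them. A complete cut tree for $T=V(G)$ is a \emph{$k$-partial Gomory--Hu tree}, and its bags are the $k$-edge-connected components. The \emph{torso} of a bag $\beta$ is obtained from $G$ by merging, for each component of the tree minus $\beta$, all its vertices into one.

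\begin{lemma}[Gomory and Hu~\cite{GH}]\label{lem:gh}
For $u,v\in\beta$, the value $\lambda(u,v)$ is the same in $G$ and in the torso of $\beta$. Suppose we replace $\beta$ by a cut tree for its torso with terminals $T\cap\beta$, and attach each former neighbor of $\beta$ to the bag holding its merged vertex. Then we obtain a cut tree for $(G,T)$.
\end{lemma}

\paragraph{Sparsifiers.}
A \emph{sparsifier} for $(G,T)$ is a graph $G'$ with a surjection $\pi\colon V(G)\to V(G')$ such that:
\begin{itemize}
\item $\min(k,\delta_{G'}(X))=\min(k,\delta_G(\pi^{-1}(X)))$ for every $X$;
\item whenever $\delta_G(S)<k$, some $X$ satisfies $\pi^{-1}(X)\cap T=S\cap T$ and $\delta_{G'}(X)\le\delta_G(S)$.
\end{itemize}
Sparsifiers compose, and the preimage of a complete cut tree for $(G',\pi(T))$ is a complete cut tree for $(G,T)$.

\begin{theorem}[Nagamochi and Ibaraki~\cite{NI}]\label{thm:ni}
In time $\Oh(n+m)$, one can find a spanning subgraph with at most $kn$ edges that preserves $\min(k,\delta(S))$ for every $S$.
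\end{theorem}

\begin{theorem}[{Chalermsook et al.~\cite[Theorem 4.1]{Mimick}}]\label{thm:mimick}
For every graph $F$ and $B\subseteq V(F)$, one can contract all but $\Oh(k^4|B|)$ edges of $F$ so that the result is a sparsifier for $(F,B)$.
\end{theorem}

Let $F$ be a subgraph of $G$ of polynomial size. Let $B$ consist of its terminals and its vertices incident with edges outside $F$. To \emph{shrink} $F$ is to find the contractions of Theorem~\ref{thm:mimick} by lookup and perform them. This gives a sparsifier for $(G,T)$, since changing a cut on $V(F)\setminus B$ affects only edges of $F$.

\paragraph{Cells.}
We need a folklore partitioning lemma; compare~\cite{Frederickson}.

\begin{lemma}\label{lem:split}
Let a connected graph have at least $h$ marked edges or at least $h$ marked vertices. In linear time we can cover it by edge-disjoint connected subgraphs and assign each mark to a subgraph containing it, so that each subgraph gets between $h$ and $3h$ marks.
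\end{lemma}
\begin{proof}
Take a spanning tree. Represent non-tree edges and marks on vertices by pendant edges. Going bottom-up, collect the remaining branches at each vertex one at a time, and cut off the collection once it has at least $h$ marks. Each branch has at most $h$ marks, so the collection has fewer than $2h$. Add the final remainder to an adjacent subgraph.
\end{proof}

We will work with families of edge-disjoint connected subgraphs, called \emph{cells}. For each vertex, list the cells containing it and join consecutive ones by a \emph{link}. The cells and links form the \emph{cell graph}. A cell with $s$ edges has at most $2s+2$ links.

\begin{definition}
A \emph{network} is a graph covered by cells of polynomial size, where a cell may be a single vertex. Each cell has a designated vertex, its \emph{sink}. Each vertex $v$ has a capacity $\sigma(v)$ which is at least the number of cells with sink $v$. These capacities define $g$, $\mu$ and $W_A$ as above.
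\end{definition}

\section{Reduction to unbreakable parts}\label{sec:decomposition}

We start with a procedure that makes $k$ passes over its input. We will run it on a graph $k$ times smaller than $G$.

\begin{lemma}\label{lem:passes}
Let $J$ be a graph with $\nu$ nodes, let $0<\psi<1/2$, and put $L=\lceil\psi^{-3}\rceil$. In time $\Oh(k(\nu+|E(J)|))$ we can delete $\Oh(k\psi\nu)$ nodes so that the following holds. Suppose that fewer than $k$ nodes of $J$ are gray, the others are red or blue, and no edge joins red to blue. Then every remaining component has at most $kL$ red nodes or at most $kL$ blue nodes.
\end{lemma}
\begin{proof}
We perform $k$ rounds on the remaining graph, each with two steps.

The first step is ball growing~\cite{Awerbuch}. While some node is unassigned, grow a BFS ball $B$ from it among the unassigned nodes. If $|B|\ge L$, stop and call $B$ \emph{big}. Otherwise, if the next layer has at most $\psi|B|$ nodes, stop and delete that layer. In both cases the nodes of $B$ become assigned. We delete at most $\psi\nu$ nodes, and all radii are at most $r=\Oh(\psi^{-1}\log L)$. A ball that is not big can be adjacent only to big balls. So each component either has fewer than $L$ nodes, or has all its nodes within distance $3r+1$ of centers of big balls.

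In the second step, consider each component $C$ of the latter kind. Mark the centers of its big balls. Mark at most $|C|/L$ further nodes so that removing them cuts a spanning tree of $C$ into pieces of at most $L$ nodes. Run a BFS from all marked nodes at once and take a spanning tree of the adjacency graph of the resulting regions. Each edge of this tree gives a path of $\Oh(r)$ nodes between two marked nodes. Delete the marked nodes and these paths; together they form a connected set. This step deletes $\Oh(r\nu/L)=\Oh(\psi\nu)$ nodes in total. Both steps take linear time.

Suppose a final component has more than $kL$ nodes of each of the two colors. In any round, consider the component $C$ containing it in the second step. If the set deleted from $C$ has no gray node, then it has one color, say blue. Every piece is adjacent to a marked node, so every piece with a red node has a gray node. Then $C$ has fewer than $kL$ red nodes, which is false. Thus each of the $k$ rounds deletes a gray node, a contradiction.
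\end{proof}

\begin{lemma}\label{lem:unbreakable}
For every polynomial $1/\eta$ there is a polynomial $Q$ with the following property. Given $G$ of maximum degree at most $3k$, in expected time $\Oh(n+m)$ we can find a set $Z_0$ of at most $\eta m$ edges such that $\min(|K\cap S|,|K\setminus S|)\le Q$ for every component $K$ of $G-Z_0$ and every $S$ with $\delta_G(S)<k$.
\end{lemma}
\begin{proof}
Put $\psi=\eta/(Ck^2)$ and $h=\lceil C(k/\psi)^2\rceil$ for a large constant $C$. Leave alone the components with fewer than $h$ edges. Split the others into cells of $h$ to $3h$ edges. Keep each link independently with probability $1/k$, and apply Lemma~\ref{lem:passes} to the sampled cell graph. This takes expected time $\Oh(n+m)$.

The result is a \emph{configuration}: a set of deleted cells and a partition of the others into classes that are connected in the cell graph. A configuration is determined by stating, for each cell, whether it is deleted, is the root of its class, or has a particular link to its parent. So there are at most $(6h+4)^{m/h}$ configurations. In ours, no sampled link joins two classes. Hence more than $\psi m$ links join different classes with probability at most
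\[(6h+4)^{m/h}e^{-\psi m/k}\le 1/2,\]
using $m\ge h$, which holds if there are any cells. If this event occurs, we repeat.

Let $Z_0$ consist of all edges at vertices that lie in a deleted cell or in cells of two classes. There are $\Oh(k\psi m)$ such vertices, so $|Z_0|\le\eta m$. Apart from the components left alone, each component of $G-Z_0$ has its edges in one class. Given $S$, color a cell gray if it contains an edge leaving $S$, and otherwise by the side it lies on. Lemma~\ref{lem:passes} gives the claim with $Q=(kL+k)(3h+1)$.
\end{proof}

Next we place sinks that distinguish the two sides of a cut.

\begin{lemma}\label{lem:structure}
For every polynomial $1/\eta\ge2$ there is a polynomial $Q$ with the following property. Given $G$ of maximum degree at most $3k$, in expected time $\Oh(n+m)$ we can partition $V(G)$ into \emph{small} and \emph{large parts}, and find an edge set $Z$ and a network $N$, such that:
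\begin{enumerate}[(a)]
\item $|Z|\le\eta m$, and $Z$ contains all edges between parts;
\item small parts have polynomial size, and large parts have more than $Q/\eta$ vertices;
\item $N$ is the subgraph of $G-Z$ on the large parts, it has at most $|Z|$ cells, $\sigma(v)$ is the number of cells with sink $v$, and all sinks are endpoints of $Z$;
\item if $\delta_G(S)<k$ and $K$ is a large part, then exactly one set $W\in\{K\cap S,K\setminus S\}$, the \emph{light side}, has at most $Q$ vertices, and it satisfies $g(W)\le\delta_G(S)$.
\end{enumerate}
\end{lemma}
\begin{proof}
Take $Z_0$ and $Q$ from Lemma~\ref{lem:unbreakable} for $\eta/2$. Put $r=3kQ$ and $h=\lceil6r/\eta\rceil$. Components of $G-Z_0$ with fewer than $h$ edges are small parts. Split every other component into connected subgraphs $F$ with $h$ to $3h$ edges, and split each $F$ into connected subgraphs with $r$ to $3r$ edges. \emph{Reserve} one of the latter so that the rest of $F$ stays connected; a leaf of a spanning tree of their intersection graph will do. The rest of $F$ becomes a cell, whose sink is a vertex shared with the reserved subgraph.

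Let $Z$ consist of $Z_0$ and the at most $3rm/h\le\eta m/2$ reserved edges. Vertices of these components that lie in no cell become singleton small parts. What remains of each component is a large part. It has at least $h/2$ edges and thus at least $h/(3k)>Q/\eta$ vertices.

It remains to bound $g(W)$. A reserved subgraph has more than $Q$ vertices. So if its sink is in the light side $W$, it contains an edge leaving $S$. These edges are distinct for distinct cells and are not in $N$. Hence $g(W)\le\delta_G(S)$.
\end{proof}

\section{Local cuts in constant time per unit of flow}\label{sec:search}

In this section $N$ is a network whose cells have at most $s=\poly(k)$ edges, and $m$ counts its edges and cells together. We are given a family of \emph{seeds} of one of two kinds. \emph{Vertex seeds} are distinct single vertices. \emph{Tile seeds} are the vertex sets of edge-disjoint connected subgraphs, each with at least one edge and each lying in one cell. Give each seed a \emph{home} cell containing it (for a tile seed, the cell of its subgraph). There are at most $m$ seeds, and at most $s+1$ of them share a home.

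\begin{theorem}\label{thm:search}
Let $1/\eps$ be polynomial. In expected time $\Oh(m+\sum_A\min(k,\mu(A)))$, where $A$ ranges over the seeds, we can \emph{certify} some seeds and find disjoint vertex sets, called \emph{pockets}, of polynomial size and volume, such that:
\begin{enumerate}[(a)]
\item every certified seed has $\mu(A)\ge k$;
\item in expectation, at most $\eps m$ seeds are neither certified nor contained in the union of the pockets;
\item for vertex seeds, every pocket equals $W_u$ for a seed $u$ with $\mu(u)<k$;
\item for tile seeds, the expected number of edges leaving pockets is at most $k\cdot|\{A:\mu(A)<k\}|+\eps m$.
\end{enumerate}
\end{theorem}

Make the cells vertex-disjoint by giving each its own copies of its vertices. Turn each link into an edge of capacity $k$ between the two copies; the other edges have capacity $1$. Each cell keeps one unit of $\sigma$ at its sink, and any surplus at a vertex goes to an arbitrary copy. We may cap $\sigma$ at $k$. A seed is represented by its copies in its home cell.

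A set with $g<k$ cuts no link, so these sets are the same as before. Thus $\min(k,\mu(A))$ is the value of a maximum flow, capped at $k$, from $A$ to the capacities $\sigma$. Every cell meeting a set $W$ has either its sink in $W$ or an edge leaving $W$. Therefore
\begin{equation}\label{eq:cells}
W\text{ meets at most }g(W)\text{ cells.}
\end{equation}

\subsection{The search}

Names of cells are too long to be packed, so we replace them by short hash values, as is done for set intersection in~\cite{BPP}. Give each cell an independent random \emph{fingerprint} of $\Oh(k\log k)$ bits. A seed is \emph{clean} if all cells within distance $k$ of its home in the cell graph have distinct fingerprints, and \emph{dirty} otherwise. There are at most $(2s+3)^k$ such cells. So we can make the probability of being dirty smaller than any prescribed $1/\poly(k)$. Any polynomial cost per dirty seed then contributes at most $\eps m/2$ in expectation. The algorithm does not know which seeds are dirty.

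The \emph{record} of a cell holds its fingerprint, its graph and its capacities. For each of its link ends, it also holds the fingerprint of the other cell, the index of the opposite end in that cell, and a bit telling whether that cell is \emph{closed}. Initially all cells are open. A record has $\poly(k)$ bits.

We process the seeds in uniformly random order, skipping those whose home is closed. For a seed $A$ we maintain a \emph{view}, which is a list of records starting with that of the home. Two link ends in the view are treated as joined if each names the other. A link end is an \emph{exit} if it leads to an open cell whose fingerprint is absent from the view. We repeat the following step.
\begin{quote}
By lookup, find a maximum integral flow from $A$ in the view, capped at $k$, and the set $W$ reachable from $A$ in its residual graph. If the value is below $k$ and $W$ has an exit, follow the actual link and add the record found there to the view. Otherwise stop.
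\end{quote}
If the search stops with value below $k$ and $W$ has no link to a closed cell, the seed \emph{claims} $W$. After each search we close every cell that has now appeared in $P$ views, and update the records of its neighbors. The polynomial $P$ is fixed below.

A newly added cell is connected, carries no flow, and has an unused sink. So each added cell, including the first, raises the flow value by at least one. A view therefore has at most $k$ cells, and each step takes constant time.

For a clean seed the view is a true induced subnetwork. Its search takes at most $\min(k,\mu(A))$ steps. If it claims $W$, then the view contains all edges leaving $W$, so $g(W)$ equals the flow value. Since $W$ is the residual reachable set, $W=W_A$.

\subsection{The effect of closed cells}

Call a seed \emph{blocked} at some moment if its home is closed, or if, in the network of the currently open cells, $\mu(A)<k$ and $W_A$ has a link to a closed cell. A clean seed that is not blocked at its turn either reaches value $k$ or makes a claim.

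\begin{lemma}\label{lem:blocked}
For a suitable polynomial $P$, the expected number of seeds blocked at their turn is at most $\eps m/2$.
\end{lemma}
\begin{proof}
Fix a moment and a vertex $z$ of the open network. Suppose $x$ seeds have $\mu(A)<k$ and $z\in W_A$ in this network. By~\eqref{eq:cells}, each such $W_A$ meets at most $k(s+1)$ seeds. Lemma~\ref{lem:minimal}(b) gives $\binom x2\le xk(s+1)$, so $x=\Oh(ks)$.

At most $km/P$ cells are ever closed, and each has $\Oh(s)$ links and seeds. So at most $b=\Oh(k^2s^2m/P)$ seeds are blocked at any moment. When $i$ seeds remain, the next one is uniform among them, and it is blocked with probability at most $\min(1,b/i)\le\sqrt{b/i}$. These probabilities sum to at most $2\sqrt{bm}$, so some $P=\Oh(k^2s^2/\eps^2)$ suffices.
\end{proof}

\subsection{Correctness analysis}

A dirty seed may have joined two link ends that do not belong together. We cannot afford to check each flow separately, since it may use many more than $k$ links. Instead, we check all flows through a link at once.

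After each search, give the seed one of $kP$ \emph{colors}, different from the colors of all earlier views that share a cell with its view. Such a color exists, because each of these at most $k$ cells was in fewer than $P$ earlier views. Each cell stores the colors it has seen and, for each color, the signed amount sent out through each of its link ends (zero for unseen colors). This is a string of $\poly(k)$ bits. Choosing the color and storing the flow take constant time per cell of the view. Each cell also keeps a list of the seeds that used it.

At the end, for every actual link, one lookup finds the colors in which the amounts at its two ends do not sum to zero. We \emph{reject} every seed of such a color that has a nonzero amount on this link. Then we repeatedly reject any seed with a nonzero amount at a link end whose opposite end lies in the view of a rejected seed of the same color.

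\begin{lemma}\label{lem:check}
No clean seed is rejected. If a seed $A$ is not rejected, its flow value is at most $\mu(A)$.
\end{lemma}
\begin{proof}
Views of one color are disjoint. Every link used by a clean seed has both ends in its view, with opposite amounts, so neither rule applies to that seed.

Now fix a color and take all seeds of that color that are not rejected. Each of their nonzero amounts is matched, at the other end of the actual link, by the opposite amount of one of these seeds. So their flows inside the cells combine into a feasible flow of the actual network, in which each of them supplies its own flow value. The total supply inside any set $W\supseteq A$ is at most $g(W)$.
\end{proof}

We certify the seeds of value $k$ that are not rejected, which proves~(a). The check costs $\Oh(m)$ plus $\poly(k)$ per dirty seed.

\subsection{Forming the pockets}

\paragraph{Vertex seeds.}
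Bucket sort the claims of the seeds that are not rejected by decreasing number of copies. Skip a claim if its seed $u$ is already in a pocket. Otherwise read the claimed set $W$ from the actual network and test three conditions: $g(W)$ equals the flow value of $u$; every proper subset of $W$ containing $u$ has larger $g$ (by lookup); and $W$ avoids the earlier pockets. If all hold, $W$ becomes a pocket. By Lemma~\ref{lem:check} it equals $W_u$, which proves~(c).

A clean claim that is not skipped passes the test. Indeed, the earlier pockets are at least as large and miss $u$, so they avoid $W_u$ by Lemma~\ref{lem:minimal}(c). Successful tests concern disjoint sets and cost $\Oh(m)$ in total. The others cost $\poly(k)$ per dirty seed.

\paragraph{Tile seeds.}
For each claim, let $U$ be the set of original vertices of degree at most $ks$ that have a copy in it. The new pocket is $U$ minus the earlier pockets. Each cell keeps a mask of its copies already seen in claims, so a claim costs constant time per cell of its view and per new copy.

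Every edge leaving a pocket leaves one of the sets $U$. For a clean seed, \eqref{eq:cells} shows that all degrees in $W_A$ are at most $ks$, so $U=W_A$ and $\delta(U)<k$. For a dirty seed, $\delta(U)\le\poly(k)$. This proves~(d).

\medskip
For both kinds of seeds, only dirty or blocked seeds can be counted in~(b). Lemma~\ref{lem:blocked} completes the proof of Theorem~\ref{thm:search}.

\section{Sparsification}\label{sec:sparsify}

\begin{theorem}\label{thm:sparsify}
There is a polynomial $\alpha$ such that, given a connected graph $G$ and a nonempty set $T$, a sparsifier for $(G,T)$ with at most $\alpha|T|$ edges can be computed in expected time $\Oh(n+m)$.
\end{theorem}

Let $q$ be a sufficiently large constant power of $k$, and put
\[q_i=(6k)^iq,\qquad M=6kq_{10}\le q^2,\qquad\eta=q^{-7},\qquad\alpha=1/\eta.\]
Assuming $|T|\le\eta m$, we describe a step that finds a sparsifier with at most $m/2$ edges in expectation, in expected time $\Oh(m)$. Repeating it until at most $\alpha|T|$ edges remain proves the theorem, since the expected costs decrease geometrically.

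Apply degree reduction and Lemma~\ref{lem:structure}. Let $T_0$ consist of $T$ and the endpoints of $Z$, so $|T_0|=\Oh(\eta m)$. We treat all of $T_0$ as terminals. Shrink $G[K]-Z$ for each small part $K$. Since $G$ is connected, this leaves $\Oh(k^4|T_0|)$ vertices in the small parts.

In a large part, we would like to keep a neighborhood of the terminals and merge everything else. However, light sides may have $Q$ vertices, and $Q|T_0|$ may exceed $m$. So we first make the light sides much smaller.

\subsection{Shrinking the light sides}

We perform ten rounds. In round $i$, split every cell with at least $q_i$ edges into connected \emph{tiles} of $q_i$ to $3q_i$ edges. Apply Theorem~\ref{thm:search} to the tiles with $\eps=\eta$, and shrink the subgraph of $N$ induced by each pocket. There are $\Oh(m/q)$ tiles, so a round takes expected time $\Oh(m)$.

When vertices are merged, their capacities add up. Cells stay connected and keep their sinks, so $N$ remains a network. Every set has the same $g$ and the same $\delta_G$ as its preimage. Consequently, light sides, defined through preimages, still have $g<k$. Likewise, the image of a certified tile is connected and is not contained in any set $W$ with $g(W)<k$. If it meets $W$, it therefore has an edge leaving $W$. Hence, after round $i$,
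\begin{equation}\label{eq:tiles}
\text{a set $W$ with $g(W)<k$ meets fewer than $k$ tiles certified in round $i$.}
\end{equation}

Call an edge of $N$ \emph{loose} after round $i$ if it survives that round and lies in no tile certified in it. Let $\ell_i$ be the number of such edges, and let $\ell_0=|E(N)|\le3m$.

\begin{lemma}\label{lem:loose}
$\mathbb{E}[\ell_{10}]=\Oh(k^4q^{-5}m)$.
\end{lemma}
\begin{proof}
At most $2\ell_{i-1}/q_i$ tiles of round $i$ have $\mu<k$. This is trivial for $i=1$. For $i>1$, such a tile has at most $3kq_{i-1}=q_i/2$ edges in tiles certified in round $i-1$, by~\eqref{eq:tiles}. So it has at least $q_i/2$ loose edges.

Let $b$ be the number of edges leaving pockets in round $i$. By Theorem~\ref{thm:search}(d), $\mathbb{E}[b]\le2k\,\mathbb{E}[\ell_{i-1}]/q+\Oh(\eta m)$. Loose edges after round $i$ come from three sources. Those incident with shrunken pockets number $\Oh(k^4(b+|T_0|))$. Those in cells with fewer than $q_i$ edges number $\Oh(q_i\eta m)$. Those in the tiles counted in Theorem~\ref{thm:search}(b) number $\Oh(q_i\eta m)$ in expectation. Thus
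\[\mathbb{E}[\ell_i]\le\Oh(k^5/q)\,\mathbb{E}[\ell_{i-1}]+\Oh(k^4q^2\eta m)\le q^{-1/2}\,\mathbb{E}[\ell_{i-1}]+\Oh(k^4q^{-5}m).\qedhere\]
\end{proof}

Let $T_1$ consist of the current terminals in $N$ and the endpoints of the edges that are loose after round ten. All edges at other vertices of $N$ lie in certified tiles. So~\eqref{eq:tiles} gives
\begin{equation}\label{eq:volume}
g(W)<k\quad\Longrightarrow\quad\vol(W\setminus T_1)<M.
\end{equation}

\subsection{Merging the rest}

We use a flow in which each vertex absorbs an amount proportional to its degree, as in local flow algorithms and expander trimming~\cite{OZ,SW}.

\begin{lemma}\label{lem:closure}
In time $\Oh(m+kM^2|T_1|)$ we can find a set $X\supseteq T_1$ of $\Oh(kM|T_1|)$ vertices with the following property. Every $W$ with $g(W)<k$ has a subset $W'\subseteq X$ with $W'\cap T_1=W\cap T_1$ and $\delta_N(W')\le\delta_N(W)$.
\end{lemma}
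\begin{proof}
We set up a new flow problem on $N$. Ignore the edges inside $T_1$ and give the others capacity $M$. Each vertex $v\notin T_1$ may absorb $\deg(v)$ units, and is \emph{full} if it does. A vertex of $T_1$ with at least $M+k$ remaining edges may absorb any amount. Every other vertex of $T_1$ is a source with supply $kM$.

Run the blocking flow algorithm of Dinitz~\cite{Dinitz} until no augmenting path has at most $M$ edges of $N$. Let $X$ consist of $T_1$ and the full vertices. The full vertices have volume at most $kM|T_1|$, which bounds $|X|$. Shortest augmenting paths continue only through sources and full vertices. So each of the at most $M$ phases scans $\Oh(kM|T_1|)$ edges. There are at most $kM|T_1|$ augmentations, each costing $\Oh(M)$. This gives the time bound.

Let $g(W)<k$. By~\eqref{eq:volume}, all vertices of $W\cap T_1$ are sources. At most $(k-1)M$ units leave $W$ and fewer than $M$ are absorbed in it, so none of these sources is exhausted. Let $W'$ be the set reachable from $W\cap T_1$ by residual paths inside $W$. A shortest such path has fewer than $M$ edges, so all vertices of $W'\setminus T_1$ are full.

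The set $U=W\setminus W'$ has no source, and every edge from $W'$ carries $M$ units into it. Therefore
\[M\cdot e(W',U)\le M\cdot e(U,V(N)\setminus W)+\vol(U).\]
As $\vol(U)<M$, integrality gives $e(W',U)\le e(U,V(N)\setminus W)$. This is equivalent to $\delta_N(W')\le\delta_N(W)$.
\end{proof}

In each large part $K$, merge $K\setminus X$ into one vertex. To see that this gives a sparsifier, take a cut with fewer than $k$ edges. In each large part, replace its light side $W$ by $W'$. The vertices that change sides are neither terminals nor endpoints of $Z$. So the cut does not grow, and it no longer splits any set $K\setminus X$.

\subsection{Time analysis}

We have $\mathbb{E}|T_1|=\Oh(k^4q^{-5}m)$, so Lemma~\ref{lem:closure} takes expected time $\Oh(m+k^5m/q)=\Oh(m)$. There are at most $|Z|$ large parts, so $\Oh(k^4|T_0|+kM|T_1|)$ vertices remain. Theorem~\ref{thm:ni} then leaves $\Oh(k^6q^{-3}m)\le m/2$ edges in expectation. Finally, we merge the images of each path created by degree reduction; no cut with fewer than $k$ edges separates them. This completes the step and proves Theorem~\ref{thm:sparsify}.

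\section{Reconstructing the structure of $k$-edge-connected components}\label{sec:tree}

We now compute a complete cut tree for $(G,T)$, where $G$ is connected. Graphs with at most $100\alpha$ edges are solved by lookup. Otherwise we apply degree reduction, and let $m$ be the new number of edges.

Form $R\subseteq T$ by sampling each terminal independently with probability $p=1/(100\alpha)$ and adding one arbitrary terminal. Find a complete cut tree $\Tt$ for $(G,R)$ by Theorem~\ref{thm:sparsify} and a recursive call. Let $H$ be the disjoint union of its torsos.

The cut above a bag of $\Tt$, rooted arbitrarily, is no larger than the degree of a terminal in that bag. So these cuts have total size at most $2m$, and $H$ has at most $3m$ edges. We build $H$ in time $\Oh(m)$ by tracing the path of each edge of $G$ through $\Tt$. Its maximum degree is at most $3k$.

Call a vertex set of $H$ \emph{free} if it avoids $R$. For $u\in T\setminus R$, put $\lambda(u)=\min(k,\lambda(u,t))$, where $t$ is any vertex of $R$ in the bag of $u$. By Lemma~\ref{lem:gh}, this is the least value of $\delta_H$ on free sets containing $u$, capped at $k$. If $\lambda(u)<k$, let $S_u$ be the minimal free set attaining it. Lemma~\ref{lem:minimal} applies to these sets.

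The \emph{level} of a vertex of $H$ is $k$ for vertices of $R$, its degree for merged vertices, and $0$ otherwise. A merged vertex stands for a minimum cut between two vertices of $R$. Hence
\begin{equation}\label{eq:level}
\text{a free set $S$ containing a vertex of level $j$ has }\delta_H(S)\ge j.
\end{equation}

We say that $u\in T\setminus R$ is \emph{solved} if we have established that $\lambda(u)=k$, or have determined $S_u$ and it has polynomial size. Our aim is to solve almost all terminals.

\subsection{Properties of the sample}

\begin{lemma}\label{lem:sample}
For every integer $h\ge1$ one can declare some terminals \emph{unlucky}, each with probability at most $2k(1-p)^h$, so that the following holds for the remaining, \emph{lucky}, terminals of $T\setminus R$, whichever tree $\Tt$ is returned.
\begin{enumerate}[(a)]
\item If $1\le j\le k$ and $X\subseteq V(H)$ has no vertex of level at least $j$, then $X$ contains at most $3h\,\delta_H(X)$ lucky terminals with $\lambda(u)\ge j$.
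\item Every vertex of $H$ lies in $S_u$ for at most $2kh$ lucky terminals $u$.
\end{enumerate}
\end{lemma}
\begin{proof}
A \emph{$j$-class} is the set of terminals in a $j$-edge-connected component of $G$. All choices made for a class below are fixed before sampling and are used only in the analysis. For each $j\le k$, a terminal will have at most two reasons to be unlucky, each of probability at most $(1-p)^h$.

\emph{Part (a).} For each $j$-class $C$, Lemma~\ref{lem:split} divides $C$ into groups of $h$ to $3h$ terminals, lying in edge-disjoint connected subgraphs of $G$. The members of a group that misses $R$ are unlucky. If $|C|<h$, we instead make $C$ a single group with subgraph $G$, and declare nobody unlucky.

It suffices to consider a set $X$ in the torso of one bag $\beta$. Let $t\in R\cap\beta$. The terminals to be counted belong to the $j$-class $C$ of $t$. The group of a lucky one contains some $w\in R$; if $|C|<h$, take $w=t$. The image of $w$ in the torso has level at least $j$, since $\lambda(w,t)\ge j$. So the subgraph of this group contains an edge leaving $X$. At most $\delta_H(X)$ groups can do so.

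\emph{Part (b).} For each $j<k$ and each $j$-class $C$, fix $\rho\in C$. For $u,v\in C$, write $u\preceq v$ if every set $Y$ with $v\in Y$, $\rho\notin Y$ and $\delta_G(Y)\le j$ contains $u$. This relation is reflexive and transitive. If no such $Y$ exists, $v$ is above all of $C$. Otherwise these sets are the minimum cuts between $v$ and $\rho$. So by Lemma~\ref{lem:minimal}(c), any two elements above $u$ are comparable. List the elements $v\succeq u$ in nondecreasing order. Declare $u$ unlucky if the list has at least $h$ entries and its first $h$ entries miss $R$. We note that
\begin{equation}\label{eq:between}
\text{if $x\preceq w\preceq y$, no set $Y$ with $\delta_G(Y)\le j$ contains $w$ and misses both $x$ and $y$.}
\end{equation}
Indeed, if $\rho\notin Y$, then $Y$ violates $x\preceq w$. Otherwise its complement violates $w\preceq y$.

Fix a vertex $z$ in the torso of $\beta$, a vertex $t\in R\cap\beta$, and $j<k$. Let $u_1,\dots,u_r$ be the terminals with $\lambda(u)=j$ and $z\in S_u$, ordered so that $S_{u_1}\subseteq\dots\subseteq S_{u_r}$. They lie in the $j$-class $C$ of $t$. We show that at most $2h$ of them are lucky.

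Let $D_b$ be the minimal set in $G$ with $u_b\in D_b$, $t\notin D_b$ and $\delta_G(D_b)=j$. We first show that $S_{u_b}\cap\beta\subseteq D_b$. Each set $B$ merged in the torso is a minimum cut between some $t'\in B$ and $t$. For any set $D$ avoiding $t$, submodularity gives $\delta(D\cup B)\le\delta(D)$ if $t'\in D$, and posimodularity gives $\delta(D\setminus B)\le\delta(D)$ otherwise. Applying this to each $B$ turns $D_b$ into a minimum cut of the torso with the same vertices in $\beta$. That cut contains $S_{u_b}$, as required. In particular, for $a\le b$ we have $u_a\in D_b$, and hence $D_a\subseteq D_b$.

Split the sequence into a prefix where $\rho\notin D_b$ and a suffix where $\rho\in D_b$.
\begin{itemize}
\item Let $a\le b$ be in the prefix. Suppose $u_b\in Y$, $\rho\notin Y$ and $\delta(Y)\le j$. Then $\delta(Y\cup D_b)\ge j$, so $\delta(Y\cap D_b)\le j$ and $D_b\subseteq Y$. Thus $u_a\preceq u_b$. Also, every $w\preceq u_b$ lies in $D_b$.
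\item Let $a\le b$ be in the suffix. Suppose $u_a\in Y$, $\rho\notin Y$ and $\delta(Y)\le j$. Then $t\in Y$, as otherwise $Y\supseteq D_a\ni\rho$. Next, $u_b\in Y$, as otherwise the complement of $Y$ would contain $D_b\ni u_a$. Thus $u_b\preceq u_a$. Also, every $w\succeq u_b$ lies in $D_b$, since the complement of $D_b$ misses $\rho$ and $u_b$.
\end{itemize}
So each of the two subsequences is a $\preceq$-chain in $\beta$, and every $w$ between its two ends has $\lambda(w,t)=j$. If such a $w$ were in $R$, then $\Tt$ would contain a cut of size $j$ separating $w$ from all of $\beta$, contrary to~\eqref{eq:between}. Hence all but the top $h$ members of each chain are unlucky. Summing over $j$ proves~(b).
\end{proof}

Choose a polynomial $h$ for which the expected number of unlucky terminals is at most $pm/2$. Put $\eta=p/(Ck^3h)$ for a large constant $C$, and apply Lemma~\ref{lem:structure} to $H$ with this $\eta$.

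\subsection{Large parts}

Add $k$ to the capacity of each vertex of $R$ in $N$. This does not change $g$ on free sets. Apply Theorem~\ref{thm:search} with $\eps=\eta$, taking as seeds the vertices of $T\setminus R$ in the large parts. Since $\mu(u)\le\deg(u)+\sigma(u)$, it takes expected time $\Oh(m)$.

Pockets containing an endpoint of $Z$ are passed to Subsection~\ref{ssec:small}. Every other pocket $W$ is free, and $g=\delta_H$ on its subsets. For $u\in W$ we have $W_u\subseteq W$, so one lookup determines $\mu(u)$ and $W_u$ for all its terminals. Thus we know $\bar\mu(u)=\min(k,\mu(u))$ for these terminals and for the certified ones. Apart from the pockets passed on, we miss $\Oh(\eta m)$ seeds in expectation.

For a large part $K$, let $j_K\in\{0,\dots,k\}$ be the largest $j$ such that more than $Q$ vertices of $K$ have level at least $j$. If $S$ is free and $\delta_H(S)<j_K$, then $S$ misses these vertices by~\eqref{eq:level}, so $K\cap S$ is the light side. By Lemma~\ref{lem:structure}(d), every seed $u\in K$ therefore satisfies
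\[\lambda(u)\ge\min(j_K,\bar\mu(u)).\]
Hence $u$ is solved whenever $\bar\mu(u)$ is known and is at most $j_K$: either $\lambda(u)=k$, or $\lambda(u)=\mu(u)$ and $S_u=W_u$.

We count the lucky terminals with $\bar\mu(u)>j_K$. There are $\Oh(\eta m/Q)$ large parts.
\begin{itemize}
\item Suppose $\lambda(u)>j_K$. Let $X$ be the set of vertices of $K$ with level at most $j_K$. It omits at most $Q$ vertices of $K$, so $\delta_H(X)\le\delta_H(K)+3kQ$. Lemma~\ref{lem:sample}(a), summed over $K$, gives $\Oh(kh\eta m)$ such terminals.
\item Suppose $\lambda(u)\le j_K$. Then $\lambda(u)<\bar\mu(u)$, so $K\cap S_u$ is not the light side and contains more than half of $K$. For fixed $K$ these sets $S_u$ pairwise intersect, so they are nested and share a vertex. Lemma~\ref{lem:sample}(b) gives $\Oh(kh\eta m)$ such terminals in total.
\end{itemize}

\subsection{Small parts}\label{ssec:small}

Consider the small parts together with the at most $2|Z|$ pockets passed on. These sets are disjoint and have polynomial size. The sum of $\delta_H$ over them is $d=\Oh(k\eta m)$.

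Let $F$ be one of these sets and let $u\in F\cap(T\setminus R)$. Call $j\le k$ \emph{safe} for $u$ if $\delta_{H[F]}(X)\ge j$ for every $X\subseteq F$ that contains $u$ and no vertex of level at least $j$. By~\eqref{eq:level}, a safe $j$ is at most $\lambda(u)$. So $u$ is solved if $k$ is safe. It is also solved if some safe $j<k$ equals $\delta_H(S)$ for a free set $S$ with $u\in S\subseteq F$, because then $S_u\subseteq F$. One lookup for $F$ tests this for all its terminals.

If $u$ remains unsolved, one of two cases holds.
\begin{itemize}
\item $\lambda(u)<k$ and $S_u\not\subseteq F$. Being connected, $S_u$ contains an endpoint of an edge leaving $F$. Lemma~\ref{lem:sample}(b) bounds the number of such lucky terminals by $\Oh(khd)$.
\item $j=\lambda(u)$ is not safe. Among the sets $X$ in the definition of safety, let $X_u$ be the minimal minimizer of $\delta_{H[F]}$. It is free, so $\delta_{H[F]}(X_u)<j\le\delta_H(X_u)$. Thus $X_u$ has an edge leaving $F$. For fixed $j$, the maximal sets $X_u$ are disjoint by Lemma~\ref{lem:minimal}(c), so there are at most $d$ of them over all $F$. At most $(k+1)d$ edges leave their union. Lemma~\ref{lem:sample}(a), summed over $j$, gives $\Oh(k^2hd)$ such lucky terminals.
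\end{itemize}

Over both subsections, the expected number of unsolved terminals is at most $pm/2+\Oh(k^3h\eta m)\le pm$.

\subsection{Completing the tree and time analysis}

Each lookup above reports only the maximal sets $S_u$ among its solved terminals. The reported sets are therefore disjoint and can be listed in time $\Oh(m)$. Each is a minimum cut between $u$ and a vertex of $R$ in its bag. By Lemma~\ref{lem:gh}, we may split them all off as new bags. Their torsos have polynomial size, so we find complete cut trees for them by lookup.

For what remains of each bag $\beta$, take its torso. Choose as terminals one vertex $t\in R\cap\beta$ and the unsolved terminals still in the bag. Apply Theorem~\ref{thm:sparsify} and recurse. Every other terminal $u$ of the bag has $\lambda(u,t)\ge k$, so it lands in the bag of $t$. The resulting tree is thus complete for all terminals of the bag. Lemma~\ref{lem:gh} assembles these trees into a complete cut tree for $(G,T)$, and we undo the degree reduction. The correctness of this tree does not depend on any random choice.

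Apart from the recursive calls, the expected time is $\Oh(m)$. The expected total number of edges passed to the recursive calls is at most
\[\alpha\,(2\,\mathbb{E}|R|+pm)\le\alpha\,(2p(m+1)+2+pm)\le 0.07m.\]
This is less than half the number of edges before degree reduction. So the expected total size of the instances halves with each level of recursion, and the whole algorithm takes expected linear time.

\begin{proof}[Proof of Theorem~\ref{thm:main}]
If $k\le(\log n)^c$, build the tables and run the algorithm on each connected component, with all vertices as terminals. Join the resulting trees by edges representing empty cuts. Otherwise $n\le2^{\poly(k)}$. Then Theorem~\ref{thm:ni}, followed by the polynomial time algorithm of Gomory and Hu~\cite{GH}, takes time $\Oh(m+n)+2^{\poly(k)}$; we contract the tree edges of weight at least $k$.
\end{proof}

\section{Open problems}\label{sec:open}

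The ideal statement would be time $\Oh(m+n)$ for every $k$, which we have not proved. It would imply a linear time test for bipartite perfect matching, by the following variant of the standard reduction to flow.

Take a bipartite graph with edge set $E$, sides $X,Y$ of equal size, and no isolated vertices. Join a new vertex $a$ to each $x\in X$ by $\deg(x)-1$ edges, and a new vertex $b$ to each $y\in Y$ by $\deg(y)-1$ edges. An integral flow of value $|E|-|X|$ from $a$ to $b$ saturates all new edges. At each old vertex $v$, the old edges then carry amounts in $\{-1,0,1\}$ towards $Y$ that sum to $\deg(v)-1$. So exactly one of them is unused, and the unused edges form a perfect matching. Conversely, a perfect matching gives such a flow. Hence a perfect matching exists if and only if $\lambda(a,b)\ge|E|-|X|$.

This suggests two intermediate goals.

\paragraph{Problem 1.} Can the $k$-edge-connected components be found in time $(m+n)\log^{\Oh(1)}k$ for all $k$? Can they be found in time $\Oh(m+n)$ for all polylogarithmic $k$?

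\bigskip

We use randomness in the decomposition, in the search and in the choice of terminals. The fingerprints appear to be the hardest use to remove.

\paragraph{Problem 2.} Is there a deterministic algorithm with running time $\Oh(m+n)+f(k)$ for some function $f$?

\bigskip

Korhonen's algorithm~\cite{Korhonen} also handles vertex separators, whereas ours relies on uncrossing edge cuts.

\paragraph{Problem 3.} Can $k$-vertex-connectivity be tested in time $\Oh(m+n)+f(k)$?

\end{document}
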